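\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\midp}{\operatorname{mid}}

\begin{document}

\title[Regularity of convex hulls]{A quasiderivative approach to the regularity of convex hulls in Cartan--Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We study the boundary of the closed convex hull of a compact set in a Riemannian manifold. In a Cartan--Hadamard manifold of any dimension, the hull of a closed immersed $C^{1,1}$ hypersurface is shown to have $C^{1,1}$ boundary, which is the best possible regularity. The same holds with $C^{1,\alpha}$ in place of $C^{1,1}$. In a general manifold, the hull of a $C^{1,1}$ domain is $C^{1,1}$ if it carries a strictly convex function, and may have corners otherwise. The proof adapts the method of quasiderivatives from stochastic control.
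\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be an $n$-dimensional Cartan--Hadamard manifold, that is, a complete simply connected manifold of nonpositive sectional curvature. Let $C$ be the closed convex hull of a compact set $K\subset M$. Formally, the principal curvatures $\kappa_1\le\dots\le\kappa_{n-1}$ of $\partial C$ solve the obstacle problem
\begin{equation}\label{obstacle}
\left\{
\begin{array}{rcll}
\kappa_1&\ge&0&\text{on }\partial C,\\
\kappa_1&=&0&\text{on }\partial C\setminus K.
\end{array}
\right.
\end{equation}
Since $\kappa_1$ is the infimum of the second fundamental form over unit vectors, this is a Bellman equation with diffusion matrices of rank one. There is a simple control problem behind it. When a particle is at $x$, the controller picks $p\in T_xM$, and a fair coin sends the particle to $\exp_x(p)$ or to $\exp_x(-p)$. The hull is the closure of the set of points from which the particle can be driven into $K$ in a bounded number of steps.

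We ask whether $\partial C$ is of class $C^{1,1}$ when $K$ is a closed $C^{1,1}$ hypersurface. In $\R^n$ the answer is yes, because a convex combination of balls of radius $r$ is a ball of radius $r$. In a curved space there are three obstacles. The equation is degenerate in all directions but one, the number of steps has no a priori bound, and every step distorts balls.

The closest earlier results are those of B.~Kleiner \cite{Kl} (1992), M.~Ghomi and J.~Spruck \cite{GS} (2022), and M.~Ghomi, J.~A.~Hoisington, M.~Raffaelli and J.~I.~Stavroulakis \cite{GHRS} (2026). In \cite{Kl} and \cite{GS} the total curvature of the hull enters the isoperimetric problem, and the lack of regularity is circumvented by passing to outer parallel hypersurfaces. The Euclidean $C^{1,1}$ result is recorded in \cite[Note 6.8]{GS}. In \cite[Section 2]{GHRS} it is pointed out that this result has not been established in Cartan--Hadamard manifolds, and $C^1$ regularity is obtained from a study of tangent cones. To our knowledge $C^1$ is the best regularity known so far; see also A.~Borb\'ely \cite{Bo} for earlier work in negative curvature. A.~Lytchak and A.~Petrunin \cite{LP} showed that, for a generic metric, a convex set with smooth boundary is strictly convex. Thus one cannot expect to describe $\partial C$ by geodesic segments ending in $K$. Such a description underlies the Euclidean regularity theory of convex envelopes \cite{GR,KK}.

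We answer the question affirmatively in all dimensions, with a bound for the principal curvatures. The result covers immersed hypersurfaces and every H\"older class $C^{1,\alpha}$, and it has a counterpart for convex envelopes of functions. The $C^{1,1}$ bound needs no sign condition on the curvature. It only needs a strictly convex function, and we show by an example that this hypothesis cannot be omitted.

The results are stated in Section 2. Section 3 contains the local lemmas and Section 4 the proofs. The method comes from the quasiderivatives of N.~V.~Krylov \cite{Kr89,Kr04}, in the form used by W.~Zhou \cite{Zh} for degenerate Bellman equations. There a perturbation of the initial point is carried along the controlled process in a way that contains free parameters, among them a dilation and a rotation. The parameters are chosen so that the perturbation is tangent to the boundary at the exit time, and so that a barrier $\mathrm B(x,\xi)$ on the tangent bundle is a supermartingale. Since we have no smooth approximate solutions to differentiate, we carry a whole ball of perturbations instead of one vector. Two other ingredients are classical. Rounding a set by inscribed balls is the geometric form of the Lasry--Lions regularization \cite{LL,AF}, and strictly convex functions have long been used to absorb curvature errors, see \cite{Ba}.

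We close the section with notation. The closed geodesic ball with center $x$ and radius $\rho\ge0$ is $\bar B(x,\rho)$, while $B_\rho$ is the Euclidean ball of radius $\rho$ about the origin of $\R^n$. The midpoint of the shortest geodesic between two nearby points is $\midp(y,y')$. Second fundamental forms are taken with respect to the inner normal. For a compact set $C$ and $r>0$,
$$C^{(r)}:=\text{the union of all closed balls of radius $r$ contained in }C.$$
The letter $N$ denotes constants which may change from line to line.

\section{Main results}

Let $(M,g)$ be a smooth complete Riemannian manifold of dimension $n\ge2$. A compact set $C\subset M$ is \emph{locally convex} if, for some $\ell>0$, it contains every geodesic of length at most $\ell$ whose endpoints are in $C$. A closed set $A\subset C$ is \emph{totally convex in $C$} if it contains every geodesic which lies in $C$ and has its endpoints in $A$. We say that $K\subset C$ \emph{generates} $C$ if no proper subset of $C$ containing $K$ is totally convex in $C$.

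In a general manifold the closed convex hull of $K$ may be defined with minimizing geodesics or with all geodesics. With either definition, a compact hull is locally convex and is generated by $K$. In a Cartan--Hadamard manifold the two definitions agree, and the hull of a compact set is compact because balls are convex.

\begin{assumption}\label{a1}
(interior balls at the generating set) The compact locally convex set $C$ is generated by a compact set $K$, and $K\subset C^{(r)}$ for some $r>0$.
\end{assumption}

The last condition holds if $K$ is a compact domain with $C^{1,1}$ boundary. It remains true when $r$ is decreased.

\begin{assumption}\label{a2}
(existence of a barrier) For some $b>0$, the sectional curvatures at points of $C$ lie in $[-b^2,b^2]$, and there is a positive $C^2$ function $w$ near $C$ with
\begin{equation}\label{barrier}
\nabla^2w\ge N_1b^2\,w\,g\quad\text{on }C.
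\end{equation}
Here $N_1\ge1$ is a constant depending only on $n$, which is fixed in Section 4.
\end{assumption}

If $\nabla^2\varphi\ge g$ on $C$, then $w=\exp(N_1b^2\varphi)$ satisfies (\ref{barrier}). So Assumption \ref{a2} amounts to the existence of a function with positive definite Hessian on $C$. We call such a function strictly convex.

\begin{theorem}\label{t1}
Suppose that Assumption \ref{a1} holds.
\begin{enumerate}
\item Let Assumption \ref{a2} hold, and set $\theta=\min_Cw/\max_Cw$. There is $r_*>0$, depending only on $\ell$, $b$, $w$ and the metric near $C$, such that if $r\le r_*$, then
\begin{equation}\label{roll}
C=C^{(\theta r)}.
\end{equation}
Consequently $\partial C$ is a $C^{1,1}$ hypersurface, and
\begin{equation}\label{kappa}
0\le\kappa_1\le\dots\le\kappa_{n-1}\le\frac{2}{\theta r}\quad\text{a.e. on }\partial C.
\end{equation}
\item Under the same assumptions, (\ref{obstacle}) holds almost everywhere.
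\item Without Assumption \ref{a2}, let $Z$ be the set of points of $\partial C$ near which $C$ is not a domain with $C^{1,1}$ boundary. Then either $Z$ is empty, or no function is strictly convex in a neighborhood of $Z$.
\end{enumerate}
\end{theorem}

In Cartan--Hadamard manifolds a barrier always exists, and more can be said.

\begin{theorem}\label{t2}
Let $M$ be a Cartan--Hadamard manifold.
\begin{enumerate}
\item Let $C$ be the closed convex hull of a compact set $K\subset\bar B(o,D)$. Suppose that the sectional curvatures in this ball lie in $[-b^2,-a^2]$, where $b>0$ and $0\le a\le b$. Set
\begin{equation}\label{theta}
\theta=(\cosh aD)^{-N_1b^2/a^2}\ \text{ if }a>0,\qquad \theta=e^{-N_1b^2D^2/2}\ \text{ if }a=0.
\end{equation}
There is $r_*=r_*(M,o,D,a,b)>0$ such that for all $r\le r_*$,
\begin{equation}\label{defect}
\max_{y\in C}\dist\big(y,C^{(\theta r)}\big)\le\max_{y\in K}\dist\big(y,C^{(r)}\big).
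\end{equation}
\item Let $0<\alpha\le1$, and let $\Gamma$ be the image of a $C^{1,\alpha}$ immersion of a closed $(n-1)$-manifold into $M$. Then the closed convex hull of $\Gamma$ has nonempty interior, and its boundary is a $C^{1,\alpha}$ hypersurface.
\item Let $f\in C^{1,1}_{loc}(M)$, and let $u$ be the largest convex function below $f$. If the set $\{u<f\}$ is bounded, then $u\in C^{1,1}_{loc}(M)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The regularity in Theorem \ref{t2}(2) is optimal. The hypersurface $\Gamma$ may itself be convex, and the hull of two disjoint round circles of equal radius in the plane is not $C^2$.

The loss in (\ref{theta}) cannot be avoided either. In hyperbolic space, let $K$ consist of two balls of radius $r$ whose centers are at distance $2D$. The neck of the hull has radius $r_0$ with $\sinh r_0=\sinh r/\cosh D$. So $\theta$ must decay exponentially in $D$, as it does in (\ref{theta}) for $a>0$. We do not know whether the Gaussian rate for $a=0$ is sharp.
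\end{remark}

\begin{remark}
Assumption \ref{a2} cannot be dropped, even in nonpositive curvature. Let $S=\mathbb H^2/G$ be a hyperbolic pair of pants with three funnels, and let $S_0$ be its convex core. The set $C=S_0\times S_0\subset S\times S$ is locally convex and has corners along $\partial S_0\times\partial S_0$. Yet it is generated by any small ball in its interior.

Indeed, let $A\ne\emptyset$ be totally convex in $C$. Its preimage in $\mathbb H^2\times\mathbb H^2$ is closed, convex and invariant under $G\times G$. Every nonempty closed convex $G$-invariant subset of $\mathbb H^2$ contains the preimage of $S_0$. Applying this to the slices in one factor, and then to those in the other, gives $A=C$.
\end{remark}

\begin{remark}
By Theorem \ref{t1}(2), the total Gauss--Kronecker curvature of $\partial C$ is an ordinary integral over $\partial C\cap K$. In \cite{Kl,GS} the corresponding fact is proved for a total curvature defined as a limit over outer parallel hypersurfaces.
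\end{remark}

\section{Auxiliary results}

In this section $C$ is compact and locally convex, and the sectional curvatures on $C$ lie in $[-b^2,b^2]$. Except in Lemma \ref{graph}, the constants $N$ depend only on $n$.

For $x\in C$, let $G_x(z)$ be the matrix of the metric in normal coordinates at $x$. The Taylor expansion of $G_x-I$ starts with a quadratic term bounded by $Nb^2|z|^2$. Hence, after decreasing $\ell$, we may assume that the injectivity radius exceeds $\ell$ on $C$, and that
\begin{equation}\label{scale}
\|G_x(\ell\,\cdot)-I\|_{C^6(B_1)}\le N\ve\quad\forall x\in C,\qquad\text{where }\ve:=b^2\ell^2\le\ve_0.
\end{equation}
The constant $\ve_0=\ve_0(n)$ is taken as small as the proofs require. In the first two lemmas we rescale the metric so that $\ell=1$, and work in normal coordinates at a point $x\in C$.

Let $\mathsf P_p$ be the parallel transport from $0$ to $p$ along the ray, and put
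$$E(p,z)=\exp_p(\mathsf P_pz).$$
Then $E(p,\cdot)$ maps $\bar B_\rho$ onto $\bar B(p,\rho)$. By (\ref{scale}), the smooth dependence of solutions of ordinary differential equations on their coefficients, and the implicit function theorem, the maps $E$, $\midp$ and $\dist^2$ differ from their Euclidean counterparts by at most $N\ve$ in $C^4$ on the ranges used below.

For $|p|\le1/10$ and $|\zeta|,|z|\le1/20$, define $\cE$ by
\begin{equation}\label{defE}
\midp\big(E(p,z+\zeta),E(-p,z-\zeta)\big)=z+\cE(p,\zeta,z).
\end{equation}

\begin{lemma}\label{taylor}
With $v=(p,\zeta)$, we have
\begin{gather*}
|\partial_z\cE|+|\partial_z^2\cE|\le N\ve|v|^2,\qquad|\partial_z\partial_v\cE|\le N\ve|v|,\\
|\partial_v^2\cE|\le N\ve(|v|+|z|),\qquad|\partial_v\cE|\le N\ve|v|(|v|+|z|),\\
|\cE|\le N\ve|v|^2(|\zeta|+|z|).
\end{gather*}
\end{lemma}

\begin{proof}
We know that $\|\cE\|_{C^4}\le N\ve$. The function $\cE$ is even in $v$ and vanishes for $v=0$. So $\cE$, $\partial_v\cE$ and their derivatives in $z$ vanish for $v=0$, which gives the first line.

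The Christoffel symbols vanish at the origin. Therefore $E$ and $\midp$ agree with the Euclidean maps up to terms of third order, and $D^2\cE(0)=0$. This gives the bound for $\partial_v^2\cE$, and integration in $v$ gives the bound for $\partial_v\cE$.

Finally, $\cE(p,0,0)=0$. Integrating $\partial_\zeta\cE(p,\cdot,0)$ and then $\partial_z\cE(p,\zeta,\cdot)$, we get the last inequality.
\end{proof}

The next lemma is a perturbative form of Blaschke's rolling theorem.

\begin{lemma}\label{rolling}
Let $0<s\le1/100$, and let $\Psi:\bar B_3\to\R^n$ satisfy $\|\Psi-\mathrm{id}\|_{C^2}\le\eta$, where $\eta$ is less than a small constant depending on $n$. Then every point of $W=s\Psi(\bar B_1)$ belongs to a geodesic ball $\bar B(c,\rho)\subset W$ with
$$|c|\le N\eta s,\qquad\rho\ge(1-N\eta)s.$$
\end{lemma}

\begin{proof}
Dilate the coordinates and the distances by $1/s$, so that $W=\Psi(\bar B_1)$. The new metric is within $N\ve$ of the Euclidean one in $C^6(B_{10})$. Write $q_c(z)=\dist(c,z)^2$. Since $q_0(z)=|z|^2$, for $|c|\le1$ we have
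\begin{equation}\label{qc}
\big\|q_c-|\cdot-c|^2\big\|_{C^2(B_2)}\le N\ve|c|.
\end{equation}
The function $U=|\Psi^{-1}|^2$ is defined on $\bar B_2$. It satisfies $W=\{U\le1\}$ and $\|U-q_0\|_{C^2(B_2)}\le N\eta$.

Fix $y\in W$. With a constant $N'$ to be chosen, put
$$\mu=1+N'\eta,\qquad c=\exp_y\Big(-\frac{\nabla U(y)}{2\mu}\Big).$$
Then $y$ is a critical point of $U-\mu q_c$. Since $\exp_y(-\nabla q_0(y)/2)=0$, we have $|c|\le N(1+N')\eta$. By (\ref{qc}), the coordinate Hessian satisfies
$$D^2(U-\mu q_c)\le\big(N-2N'+N\ve(1+N')\big)\eta I\le0\quad\text{in }B_2,$$
if $N'$ is large and $\ve_0$ is small. Hence
$$U(z)\le U(y)+\mu\big(q_c(z)-q_c(y)\big)\quad\text{in }B_2.$$
Set $\rho^2=q_c(y)+(1-U(y))/\mu$. Both $q_c(y)$ and $U(y)$ are within $N\eta$ of $|y|^2$, so $|\rho-1|\le N\eta$. The ball $\bar B(c,\rho)$ contains $y$ and lies in $B_2$, and $U\le1$ on it.
\end{proof}

We now treat one step of the controlled walk. A ball of perturbations at the initial point is carried to the two possible next positions by the linear maps $(r_\pm/s)T_\pm$ in the proof below. These are our quasiderivatives. The factors $r_\pm/s$ are the dilations, and $T_\pm$ contain the rotations.

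\begin{lemma}\label{twoballs}
There is $N_0=N_0(n)\ge1$ with the following property. Let $\bar B(x_\pm,r_\pm)\subset C$, where $r_\pm\ge0$, and put
$$t=\tfrac12\dist(x_+,x_-),\qquad s=\tfrac12(r_++r_-),\qquad x=\midp(x_+,x_-).$$
Suppose that
$$t\le\ell/10,\qquad0<s\le\ell/100,\qquad|r_+-r_-|\le2t.$$
Then for any $y_\pm\in\bar B(x_\pm,r_\pm)$, the point $y=\midp(y_+,y_-)$ belongs to a ball $\bar B(c,\rho)\subset C$ with
\begin{equation}\label{step}
\rho\ge s\,e^{-N_0b^2t^2},\qquad\dist(c,x)\le N_0b^2t^2s.
\end{equation}
\end{lemma}

\begin{proof}
The statement is scale invariant, so let $\ell=1$ and $\ve=b^2$. In normal coordinates at $x$ we have $x_\pm=\pm p$ with $|p|=t$. Put
$$\mu_\pm=\frac{r_\pm}{2s},\qquad\sigma=\mu_+-\mu_-.$$
Then $\mu_++\mu_-=1$ and $s|\sigma|\le t$.

Given linear maps $T_\pm$ of $\R^n$ of norm at most one, set
$$S=\mu_+T_++\mu_-T_-,\qquad\Sigma=\mu_+T_+-\mu_-T_-,$$
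and define, for $|z|\le3$,
\begin{equation}\label{Psi}
\begin{aligned}
\Psi(z)&=s^{-1}\midp\big(E(p,r_+T_+z),E(-p,r_-T_-z)\big)\\
&=Sz+s^{-1}\cE(p,s\Sigma z,sSz).
\end{aligned}
\end{equation}
For $|z|\le1$ the two points in the first line belong to the given balls. By local convexity, $s\Psi(\bar B_1)\subset C$.

We claim that
\begin{equation}\label{close}
s\|\Sigma\|\le2t\quad\Longrightarrow\quad\|\Psi-S\|_{C^2(B_3)}\le N\ve t^2.
\end{equation}
Indeed, in (\ref{Psi}) we have $|v|\le7t$, the last two arguments of $\cE$ have length at most $3s$, and $\|S\|,\|\Sigma\|\le1$. So Lemma \ref{taylor} gives
\begin{align*}
|\Psi-S|&\le N\ve t^2,\\
|D\Psi-S|&\le N\ve\big(t^2+\|\Sigma\|t(t+s)\big)\le N\ve t^2,\\
|D^2\Psi|&\le N\ve s\big(t^2+\|\Sigma\|t+\|\Sigma\|^2(t+s)\big)\le N\ve t^2.
\end{align*}

By Lemma \ref{rolling} with $\eta=N\ve t^2$, it now suffices to choose $T_\pm$ so that
\begin{equation}\label{goal}
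s\|\Sigma\|\le2t,\qquad\|S-I\|\le\ve t^2,\qquad y\in s\Psi(\bar B_1).
\end{equation}
Write $y_\pm=E(\pm p,r_\pm e_\pm)$ with $|e_\pm|\le1$, and put
$$z_0=\mu_+e_++\mu_-e_-,\qquad\zeta_0=\mu_+e_+-\mu_-e_-,\qquad\beta=\sqrt{1-|z_0|^2}.$$
Then $y=sz_0+\cE(p,s\zeta_0,sz_0)$. Moreover,
$$\beta^2\ge\mu_+\mu_-|e_+-e_-|^2,\qquad\zeta_0-\sigma z_0=2\mu_+\mu_-(e_+-e_-).$$
Since $4\mu_+\mu_-\le1$, it follows that
\begin{equation}\label{beta}
|\zeta_0-\sigma z_0|\le\beta.
\end{equation}

First try $T_\pm=I$. Then $S=I$ and $\Sigma=\sigma I$, so the first two conditions in (\ref{goal}) hold. By (\ref{beta}) and the bound for $\partial_v\cE$,
$$|y/s-\Psi(z_0)|\le N\ve\beta(t+\beta).$$
By (\ref{close}), $\Psi^{-1}$ is $2$-Lipschitz on $\bar B_2$. Therefore
$$|\Psi^{-1}(y/s)|\le1-\frac{\beta^2}{2}+N\ve\beta(t+\beta).$$
For small $\ve_0$, the right-hand side is at most $1$ whenever $\beta\ge N_2\ve t$, where $N_2=N_2(n)$. In this case (\ref{goal}) holds.

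Now let $\beta<N_2\ve t$, so that in particular $z_0\ne0$. Take a two-dimensional subspace containing $e_+$ and $e_-$, and identify it isometrically with $\mathbb C$ in such a way that $z_0/|z_0|=1$. Let $T_\pm$ be multiplication by the complex number $e_\pm$ on this plane, and the identity on its orthogonal complement. Then $\|T_\pm\|\le1$ and $T_\pm(z_0/|z_0|)=e_\pm$, so that
$$y=s\Psi(z_0/|z_0|).$$
On the plane, $S$ and $\Sigma$ are multiplications by $|z_0|$ and $\zeta_0$. On the complement, they are multiplications by $1$ and $\sigma$. Using (\ref{beta}), we get
$$\|S-I\|=1-|z_0|\le\beta^2\le\ve t^2,\qquad s\|\Sigma\|\le s(|\sigma|+\beta)\le2t,$$
if $\ve_0$ is small. Thus (\ref{goal}) holds again.
\end{proof}

The last lemma converts interior balls into regularity. Here the constants may depend on $C$ and on the chart.

\begin{lemma}\label{graph}
Let $y\in\partial C$ be a limit of interior points of $C$.
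\begin{enumerate}
\item In a suitable smooth chart, $C$ coincides near $y$ with the epigraph of a Lipschitz function $u$.
\item Take any such chart, and let $0<\alpha<1$. Suppose that for all small $r$, every point of $\partial C$ in a fixed neighborhood of $y$ is within $Nr^{(1+\alpha)/(1-\alpha)}$ of $C^{(r)}$. Then $u$ is $C^{1,\alpha}$ near $y$. If these points belong to $C^{(r)}$ for some $r>0$, then $u$ is $C^{1,1}$ near $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a small ball in the interior of $C$, within distance $\ell/2$ of $y$. The shortest geodesics from points of $C$ near $y$ to this ball lie in $C$. So, in normal coordinates at $y$, the set $C$ contains a translate of a fixed truncated open cone at each of its points near $y$. This proves (1).

For (2), write points of the chart as $(x',x_n)$, and let $L$ be a Lipschitz constant of $u$. The geodesic midpoint of two points differs from their coordinate midpoint by at most $N$ times the square of their distance. Hence
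$$\Delta_hu(x'):=u(x'+h)+u(x'-h)-2u(x')\ge-N|h|^2,$$
that is, $u$ is semiconvex.

Suppose that $(x',u(x'))$ is within distance $\eta$ of $C^{(r)}$, with $r$ and $\eta$ small. A geodesic ball of radius $r$ is a union of coordinate balls of radius $r/N$. So a coordinate ball $B\subset C$ of that radius comes within $N\eta$ of the point. Put
$$V(\xi)=\min_{(z',z_n)\in B}\big(z_n+L|\xi-z'|\big).$$
Then $u\le V$ and $V(x')\le u(x')+N\eta$. The function $V$ is convex and $L$-Lipschitz, and its epigraph is a union of translates of $B$. Therefore $D^2V\le(N/r)I$, and
$$\Delta_hu(x')\le N\big(\eta+|h|^2/r\big).$$
If $\alpha<1$, take $r=|h|^{1-\alpha}$. If $\alpha=1$, take $r$ fixed and $\eta=0$. In both cases $\Delta_hu\le N|h|^{1+\alpha}$. Together with semiconvexity, this gives
$$|u(x'+h)-u(x')-(P,h)|\le N|h|^{1+\alpha}$$
for any subgradient $P$ at $x'$, uniformly in $x'$. Thus $u\in C^{1,\alpha}$.
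\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}

We fix $N_1=12N_0$, and decrease $\ve_0$ so that $N_1\ve_0\le1$. Let $C$, $b$ and $\ell$ be as in Section 3. Let $w$ be a positive $C^2$ function near $C$, and choose $L>0$ with $|\nabla\log w|\le L$ on $C$. Put
\begin{equation}\label{radius}
r_*=\min\Big(\frac{\ell}{200},\frac1L\Big),\qquad R(x)=\frac{r\,w(x)}{\max_Cw},\quad\text{where }0<r\le r_*.
\end{equation}
Then $R\le r$ and $|\nabla R|\le1$ on $C$.

For $0<\lambda\le1$, let $\cA_\lambda$ be the union of all balls $\bar B(x,\rho)\subset C$ with $\rho\ge\lambda R(x)$. We may require $\rho=\lambda R(x)$ without changing the union. Indeed, let $y\in\bar B(x,\rho)$. Move the center toward $y$ at unit speed, decrease the radius at unit speed, and stop when equality occurs. If the center reaches $y$ first, use $\bar B(y,\lambda R(y))$.

It follows that the sets $\cA_\lambda$ are compact, decrease with $\lambda$, and satisfy $\cA_\lambda=\bigcap_{\lambda'<\lambda}\cA_{\lambda'}$. The same sliding argument shows that
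\begin{equation}\label{sandwich}
C^{(r)}\subset\cA_1\subset C^{(\theta r)}\quad\text{for }0<\theta\le\frac{\min_Cw}{\max_Cw}.
\end{equation}

\begin{remark}
In the language of \cite{Zh}, the barrier is $\mathrm B(x,\xi)=|\xi|^2/R(x)$. With $r_\pm=R(x_\pm)$, the quasiderivatives $\xi_\pm=(r_\pm/s)T_\pm\xi$ satisfy
$$\tfrac12\mathrm B(x_+,\xi_+)+\tfrac12\mathrm B(x_-,\xi_-)\le\frac{|\xi|^2}{s}\le e^{-N_1b^2t^2/4}\,\mathrm B(x,\xi),$$
by (\ref{gain}) below. So $\mathrm B$ is a strict supermartingale, and its decay pays for the loss in (\ref{step}).
\end{remark}

In the next two lemmas we assume that
\begin{equation}\label{local}
\nabla^2w\ge N_1b^2wg\ \text{ at all points of $C$ within distance $\ell$ of }C\setminus\cA_1.
\end{equation}

\begin{lemma}\label{onestep}
Let $y_\pm\in\cA_\lambda$ and $\dist(y_+,y_-)=2h\le\ell/10$. Then $y=\midp(y_+,y_-)$ belongs to $\cA_\lambda$. If $h>r$ and $\lambda<1$, then $y\in\cA_{\lambda'}$ for some $\lambda'>\lambda$.
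\end{lemma}

\begin{proof}
We may assume that $y\notin\cA_1$. Choose balls $\bar B(x_\pm,r_\pm)\subset C$ containing $y_\pm$, with $r_\pm=\lambda R(x_\pm)$, and define $t$, $s$ and $x$ as in Lemma \ref{twoballs}. Then $|t-h|\le r$. The shortest geodesic from $x_-$ to $x_+$ lies in $C$ and within distance $\ell$ of $y$. Since $|\nabla R|\le1$ along it, the hypotheses of Lemma \ref{twoballs} hold.

Parametrize this geodesic by arclength as $\gamma:[-t,t]\to C$. By (\ref{local}), the even function $F(\tau)=\frac12[R(\gamma(\tau))+R(\gamma(-\tau))]$ satisfies $F''\ge N_1b^2F$. Since $N_1b^2t^2\le1$, we obtain
\begin{equation}\label{gain}
s=\lambda F(t)\ge\lambda R(x)\cosh\big(\sqrt{N_1}\,bt\big)\ge\lambda R(x)e^{N_1b^2t^2/4}.
\end{equation}
Let $\bar B(c,\rho)\subset C$ be the ball containing $y$ given by Lemma \ref{twoballs}. Since $Ls\le1$,
$$R(c)\le R(x)e^{L\dist(c,x)}\le R(x)e^{N_0b^2t^2}.$$
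Combining this with (\ref{step}), (\ref{gain}) and $N_1=12N_0$, we find
$$\rho\ge\lambda R(c)\,e^{N_0b^2t^2}.$$
This proves both assertions, because $t>0$ when $h>r$.
\end{proof}

\begin{lemma}\label{convex}
The set $\cA_1$ is totally convex in $C$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a geodesic in $C$ with endpoints in $\cA_1$. If its length is at most $\ell/10$, then repeated use of Lemma \ref{onestep} shows that all its dyadic points are in $\cA_1$. Since $\cA_1$ is closed, $\gamma\subset\cA_1$.

Otherwise, divide $\gamma$ by points $y_0,\dots,y_m$ into arcs of equal length $h\in[\ell/40,\ell/20]$. Note that $h>r$. By the first case, it suffices to show that each $y_j$ is in $\cA_1$.

We first check that each $y_j$ belongs to a ball of positive radius contained in $C$. This holds for $j=0$ and $j=m$. Let $0<j<m$, and suppose that $y_{j-1}\in\bar B(x_+,r_+)\subset C$ with $r_+>0$. By sliding, we may assume that $r_+\le\ell/200$. Apply Lemma \ref{twoballs} with
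$$y_+=y_{j-1},\qquad x_-=y_-=y_{j+1},\qquad r_-=0.$$
This is allowed since $r_+\le2h-r_+\le2t\le2h+r_+$. It gives the required ball at $y_j$, and the claim follows by induction.

Thus the numbers $\lambda_j=\max\{\lambda\le1:y_j\in\cA_\lambda\}$ are well defined and positive, and $\lambda_0=\lambda_m=1$. Suppose that their minimum $\lambda_j$ is less than $1$. Then $0<j<m$ and $y_{j\pm1}\in\cA_{\lambda_j}$. By Lemma \ref{onestep}, $y_j\in\cA_{\lambda'}$ for some $\lambda'>\lambda_j$, which is a contradiction.
\end{proof}

We prove the assertions of the two theorems in turn.

\begin{proof}[Proof of Theorem \ref{t1}(1)]
Assumption \ref{a2} implies (\ref{local}). By (\ref{sandwich}) and Lemma \ref{convex}, the set $\cA_1$ contains $K$ and is totally convex in $C$. Since $K$ generates $C$, we have $\cA_1=C$, and (\ref{sandwich}) gives (\ref{roll}).

In particular $C$ is the closure of its interior, and $\partial C$ is a $C^{1,1}$ hypersurface by Lemma \ref{graph}. At a point of twice differentiability, the second fundamental form is nonnegative by local convexity. It is also at most that of an inscribed tangent sphere of radius $\theta r$. By (\ref{scale}), the principal curvatures of this sphere do not exceed $2/(\theta r)$. This proves (\ref{kappa}).
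\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}(2)]
Suppose that $\partial C$ is twice differentiable at $y\notin K$, and that $\kappa_1(y)>0$. Take normal coordinates $(x',x_n)$ at $y$, with the $x_n$-axis along the inner normal. For some $c>0$ and all small $\delta$,
$$C\cap\bar B_\delta\subset\{x_n\ge2c|x'|^2\},\qquad K\cap\bar B_\delta=\emptyset.$$
Put $\chi=c|x|^2-x_n$. If $\delta$ is small, then $\chi$ is strictly convex on $\bar B_\delta$, because the Christoffel symbols vanish at $y$. Also $\chi<0$ on $(C\cap\bar B_\delta)\setminus\{y\}$. Choose $\eta>0$ with $\chi<-\eta$ on $C\cap\partial B_\delta$, and let
$$A=C\setminus\{x\in B_\delta:\chi(x)>-\eta\}.$$
This set is closed, contains $K$, and does not contain $y$. If a geodesic in $C$ with endpoints in $A$ entered $C\setminus A$, then $\chi$ would have an interior local maximum along it, which is impossible. So $A$ is totally convex in $C$, contrary to Assumption \ref{a1}.
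\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}(3)]
The set $Z$ is compact. Suppose that some function is strictly convex near $Z$. Multiplying it by a constant and by a cutoff function, we obtain a $C^2$ function $\varphi$ on $M$ with $\nabla^2\varphi\ge g$ near $Z$. Fix a curvature bound $b>0$ on $C$, and decrease $\ell$ so that $\nabla^2\varphi\ge g$ within distance $2\ell$ of $Z$. Let $w=\exp(N_1b^2\varphi)$.

By the definition of $Z$ and compactness, if $r$ is small then $C^{(r)}$ contains $K$ and all points of $C$ at distance at least $\ell$ from $Z$. Hence $C\setminus\cA_1$ lies within distance $\ell$ of $Z$, and (\ref{local}) holds. As in the proof of part (1), $\cA_1=C$ and $\partial C$ is $C^{1,1}$. Thus $Z=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}(1)]
Let $d=\dist(o,\cdot)$. The Hessian comparison theorem gives, in $\bar B(o,D)$,
$$\nabla^2(d^2/2)\ge g,\qquad\nabla^2\cosh(ad)\ge a^2\cosh(ad)\,g.$$
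So (\ref{barrier}) is satisfied by
$$w=(\cosh ad)^{N_1b^2/a^2}\ \text{ if }a>0,\qquad w=e^{N_1b^2d^2/2}\ \text{ if }a=0.$$
We have $C\subset\bar B(o,D)$, so $\min_Cw/\max_Cw\ge\theta$. The numbers $\ell$ and $L$, and hence $r_*$, can be chosen for the whole ball, independently of $K$.

If $C^{(r)}=\emptyset$, the right-hand side of (\ref{defect}) is infinite. Otherwise $\cA_1$ is nonempty, and it is convex in $M$ by Lemma \ref{convex}. In a Cartan--Hadamard manifold the distance to a closed convex set is a convex function \cite[Corollary II.2.5]{BH}. Its sublevel sets are therefore closed and convex, and
$$\max_C\dist(\cdot,\cA_1)=\max_K\dist(\cdot,\cA_1).$$
Now (\ref{defect}) follows from (\ref{sandwich}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}(2)]
Let $C$ be the hull of $\Gamma$. Fix $y\in\Gamma$ and an embedded sheet of $\Gamma$ through $y$. In the global normal coordinates at $y$, the set $\Gamma$ cannot lie in the hyperplane tangent to the sheet. Otherwise it would be both open in that hyperplane and compact. So there is $\tilde y\in\Gamma$ such that the geodesic from $y$ to $\tilde y$ is transversal to the sheet.

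In polar coordinates centered at $\tilde y$, the sheet is near $y$ a radial graph of class $C^{1,\alpha}$, and $C$ contains the radial segments from $\tilde y$ to it. In particular $C$ has interior points. Being convex, it is the closure of its interior.

By compactness, $\Gamma$ is covered by finitely many compact pieces with the following property. In a smooth chart, the piece lies on the graph $x_n=\phi(x')$ of a $C^{1,\alpha}$ function, and near the piece $C$ contains the region above this graph. Let $(y',\phi(y'))$ be a point of the piece. For any fixed $\Lambda\ge1$ and all small $r$, Young's inequality gives
$$\phi(x')\le\phi(y')+(D\phi(y'),x'-y')+\frac{|x'-y'|^2}{\Lambda r}+\eta(r),$$
where $\eta(r)=N(\Lambda)r^{(1+\alpha)/(1-\alpha)}$ if $\alpha<1$, and $\eta(r)=0$ if $\alpha=1$.

Consider the geodesic ball of radius $r$ which is tangent from above to the paraboloid on the right, at the point over $y'$. In the chart it is a convex body with principal curvatures at least $1/(Nr)$. So, if $\Lambda$ is fixed large enough, it lies above the paraboloid, and hence in $C$. Thus
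$$\max_\Gamma\dist\big(\cdot,C^{(r)}\big)\le N\eta(r)\quad\text{for all small }r.$$
By (\ref{defect}), every point of $C$ is within $N\eta(r)$ of $C^{(\theta r)}$. Since $\theta$ does not depend on $r$, Lemma \ref{graph} shows that $\partial C$ is of class $C^{1,\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}(3)]
Let $Q$ be any closed ball whose interior contains the closure of $\{u<f\}$, and let $Q'$ be a larger concentric ball. In the Cartan--Hadamard manifold $M\times\R$, consider the compact convex set
$$C=\{(x,\tau):x\in Q',\ u(x)\le\tau\le\max_{Q'}f+1\}.$$
Choose $w$ as in the proof of part (1). For small $r$, the graph of $f$ over $Q$ lies in $C^{(r)}\subset\cA_1$. Since $\cA_1$ is convex, the function
$$\tilde u(x)=\min\{\tau:(x,\tau)\in\cA_1\},\quad x\in Q,$$
is convex, and $u\le\tilde u\le f$ on $Q$. In particular $\tilde u=u$ near $\partial Q$. Extending $\tilde u$ by $u$ outside $Q$, we get a convex function on $M$ below $f$. Hence $\tilde u=u$.

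So the graph of $u$ over $Q$ lies in $\cA_1\subset C^{(\theta r)}$. The convex function $u$ is locally Lipschitz, and Lemma \ref{graph}(2), applied in product charts, shows that it is $C^{1,1}_{loc}$ in the interior of $Q$. Since $Q$ can be taken arbitrarily large, the theorem is proved.
\end{proof}

\end{document}
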